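\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{overview}[theorem]{Overview}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Log}{{\rm Log}}

\begin{document}

\title{A logarithm for the units of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cokernel of $J$ is an infinite loop space in two ways,
under loop sum and under the composition product.
We prove that the two structures are equivalent at every prime.
The equivalence is induced by a map of spectra from the connected
spectrum of units of the $p$-complete sphere to the sphere itself.
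This map is unique up to a scalar, and in Morava $E$-theory of each
height it is an explicit multiple of Rezk's logarithm.
As a consequence, we describe the spectrum of units of the sphere
in terms of the sphere and the image of $J$.
\end{abstract}

\maketitle

\section{Introduction}

An $E_\infty$-ring spectrum $R$ has a spectrum of units $gl_1R$.
Its connected cover $sl_1R$ deloops the component $SL_1R$ of $1$ in
$\Omega^\infty R$. Subtracting $1$ identifies this space with the
component of $0$, so that a single space carries a multiplicative and an
additive infinite loop structure. For the sphere spectrum, the
multiplicative structure governs stable spherical fibrations and
orientations \cite{May}, and the additive one gives stable cohomotopy.
It is thus a basic problem to express the first in terms of the second.

The corresponding problem for $K$-theory was solved in the 1970s.
Atiyah-Segal~\cite{AS} constructed exponential isomorphisms in $p$-adic
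$K$-theory, and Adams-Priddy~\cite{AP} proved that $BSO_\otimes$ and
$BSO_\oplus$ are equivalent as infinite loop spaces at each prime.
Now let $\Sp$ be the $p$-complete sphere spectrum.
Sullivan split the space $SL_1\Sp$ as the product of the image of $J$
and a space called the cokernel of $J$.
For odd $p$, work of Tornehave and May shows that this is a splitting of
infinite loop spaces, and that the two structures on the image of $J$
are equivalent \cite[VIII.4]{May}.
What remains is the cokernel of $J$, whose two deloopings are
\[ c_\oplus=\tau_{\ge1}\,{\rm fib}(\Sp\to\Sp_{K(1)}),\qquad
   c_\otimes=\tau_{\ge1}\,{\rm fib}(gl_1\Sp\to gl_1\Sp_{K(1)}).\]
The homology operations of the two structures on $\Omega^\infty\Sp$
were studied by Madsen~\cite{Madsen} and May~\cite{CLM}.
To our knowledge, it has remained undecided whether $c_\otimes$
and $c_\oplus$ are equivalent.

Chromatic homotopy theory gives an answer one height at a time.
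Bousfield~\cite{Bousfield2} and Kuhn~\cite{Kuhn} showed that the
$K(n)$-localization of a spectrum depends only on its underlying space
when $n\ge1$. This yields $K(n)$-equivalences
\[ \ell_n: gl_1R\longrightarrow L_{K(n)}R, \]
and in particular $L_{K(n)}c_\otimes\simeq L_{K(n)}c_\oplus$.
Rezk~\cite{Rezk} found that in Morava $E$-theory $E_n$ the operation
$\ell_n$ is a logarithm composed with a sum of Hecke operators.
Ando-Hopkins-Rezk~\cite{AHR} determined how the logarithms of heights
$1$ and $2$ fit together for topological modular forms.
The construction of $\ell_n$ uses $v_n$-periodic self-maps,
and it gives no map before localization.

We construct a logarithm with values in $\Sp$ itself.
To specify it, we use its effect on the classifying space of a finite
$p$-group $H$. By the Segal conjecture, $\Sp^0(BH)$ is the $p$-completed
Burnside ring of $H$. We write $\phi_K$ for the number of fixed points of
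a subgroup $K$, $\mu$ for the M\"obius function of the lattice of
subgroups, and $d(H)$ for the minimal number of generators of $H$.
For $d\ge1$, we put
\[ \gamma_d=\prod_{i\ge d-1}(1-p^i)\in\Z_p .\]
Thus $\gamma_1=0$, and $\gamma_d$ is a unit for $d\ge2$.

\begin{theorem}[{Theorem~\ref{thm:logarithm}}]\label{Main1}
The group $[sl_1\Sp,\Sp]$ of homotopy classes of maps of spectra is
isomorphic to $\Z_p$. It has a unique generator $\ell$ such that
\[ \phi_H(\ell(x))=\gamma_{d(H)}\sum_{K\le H}
   \frac{\mu(K,H)}{[H:K]}\,\log\phi_K(x) \]
for every nontrivial finite $p$-group $H$ and every $x\in(sl_1\Sp)^0(BH)$.
\end{theorem}

The map $\ell$ answers the question about the cokernel of $J$.

\begin{theorem}[{Theorem~\ref{thm:cokJ}}]\label{Main2}
At every prime $p$, the map $\ell$ induces an equivalence of spectra
$c_\otimes\simeq c_\oplus$.
\end{theorem}

Let $j$ be the cofiber of $c_\oplus\to\Sp$, which is the connective
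image of $J$ spectrum, and let $j_\otimes$ be the cofiber of
$c_\otimes\to sl_1\Sp$. We show that $\ell$ becomes $\gamma_n\ell_n$ in
$E_n$-theory for every $n\ge1$ (Proposition~\ref{prop:chromatic}).
The case $n=1$ leads to a description of the whole of $sl_1\Sp$.

\begin{theorem}[{Theorem~\ref{thm:units}}]\label{Main3}
The spectrum $sl_1\Sp$ is the homotopy pullback of the unit $\Sp\to j$
along the unique map $j_\otimes\to j$ which lifts $\varepsilon\ell_1$.
Here $\varepsilon\in\pi_0\Sp_{K(1)}$ is zero if $p$ is odd,
and is the element of order $2$ if $p=2$. In particular,
\[ sl_1\Sp\simeq\tau_{\ge1}j\vee c_\oplus\qquad\mbox{for odd $p$}.\]
\end{theorem}

The main tool is an operator which turns an arbitrary pointed map
$\Omega^\infty X\to\Omega^\infty\Sp$ into a loop map, and a $k$-fold loop
map into a $(k+1)$-fold loop map. It takes the place of the
Bousfield-Kuhn functor. It is built from the circle transfer, which is
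split by the Segal conjecture. This splitting is known
(cf.~\cite{Feshbach,BHM,NS}); what we add is its use for delooping.
We compute the operator on Burnside rings by approximating the circle by
finite cyclic groups, and obtain an infinite loop map by compactness.
On Burnside rings the result is an analogue of the integral logarithm
of Oliver and Taylor for $p$-adic group rings \cite{Oliver}.

\begin{overview}\rm
In \S\ref{section:delooping} we define the delooping operator and
express it as a limit of operators attached to finite cyclic groups.
In \S\ref{section:logarithm} we determine the possible effect of a map
$sl_1\Sp\to\Sp$ on Burnside rings. We then apply the operator to the map
$x\mapsto x-1$, and prove Theorem~\ref{Main1}.
In \S\ref{section:comparison} we deduce Theorem~\ref{Main2}
from a comparison of volumes of $p$-adic lattices.
We finish by relating $\ell$ to the maps $\ell_n$,
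which gives Theorem~\ref{Main3}.
\end{overview}

\begin{notation}\rm
Throughout, $p$ is an arbitrary prime, $\Sp$ is the $p$-complete sphere
spectrum, and $\Sp_{K(n)}$ is its $K(n)$-localization.
For a spectrum $X$ and a space $Z$, the unreduced cohomology is
$X^i(Z)$. We write $\T$ for the circle group, and $\T_j$ for its
subgroup of order $p^j$.
The $p$-adic logarithm on $1+p\Z_p$ is denoted by $\log$.
It satisfies $\log u=\lim_m (u^{p^m}-1)/p^m$.
Its kernel is trivial if $p$ is odd, and is $\{\pm1\}$ if $p=2$.
\end{notation}


\section{Delooping maps into the sphere}\label{section:delooping}

This section concerns maps from a general infinite loop space to
$\Omega^\infty\Sp$. The multiplication of $\Sp$ plays no role yet.

\subsection{Transfers}

We begin by fixing the topology on stable cohomotopy and
recalling the properties of transfers.

Let $Z$ be a countable CW-complex, written as an increasing union of
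finite subcomplexes $Z_m$. The groups $\Sp^i(Z_m)$ are finitely generated
$\Z_p$-modules, and $\lim^1$ vanishes for towers of compact groups.
Hence $\Sp^i(Z)=\lim_m\Sp^i(Z_m)$ is an abelian pro-$p$ group,
and maps of spaces induce continuous homomorphisms.
An abelian pro-$p$ group $M$ with $M/pM$ finite is a finitely generated
$\Z_p$-module with the $p$-adic topology, and every homomorphism between
two such groups is continuous.

Let $X$ be a spectrum. A finite covering $\pi:E\to B$ has a transfer
$\pi_!:X^i(E)\to X^i(B)$, and an oriented circle bundle has a transfer
$\pi_!:X^i(E)\to X^{i-1}(B)$ (see \cite[Chapter~IV]{LMS}).
Transfers are induced by stable maps. They commute with pullback of
bundles, and the transfer of a finite covering followed by that of a
circle bundle is the transfer of the composite.
We choose signs so that, for the trivial bundle $\pi:S^1\times B\to B$
and the collapse map $q:S^1\times B\to\Sigma B_+$, we have
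\begin{equation}\label{eq:trivial-bundle}
 \pi_!\,q^*v=v\qquad
 \mbox{for } v\in\widetilde X^0(\Sigma B_+)=X^{-1}(B).
\end{equation}

We take $B\T_j=E\T/\T_j$. The covering $E\T\to B\T_j$ and the principal
$\T/\T_j$-bundle $B\T_j\to B\T$ give transfers
\[ X^0(Z)\stackrel{\tr_j}{\longrightarrow}X^0(Z\times B\T_j)
   \stackrel{t_j}{\longrightarrow}X^{-1}(Z\times B\T),\]
and $t_j\circ\tr_j=t_0$ for all $j$.
The operation $t_0$ is represented by a map
$t_0:\Sigma X\to F(B\T_+,X)$ which is natural in $X$.

\subsection{A retraction of the circle transfer}

Here we split the map $t_0$ when $X=\Sp$.

Let $m:B\T\times B\T\to B\T$ be induced by $(s,t)\mapsto s^{-1}t$, and put
\[ \nu=m^*t_0(1)\in\Sp^{-1}(B\T\times B\T).\]
This is the transfer of $1$ along the diagonal of $B\T$.
Let $P$ be the $p$-completion of $\Sigma^\infty_+B\T$.
The adjoint of $\nu$ is the norm map
${\rm Nm}:\Sigma P\to F(B\T_+,\Sp)$, and the restriction of ${\rm Nm}$ to
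the base point of $B\T$ is $t_0$. Let
${\rm inf}:F(B(\T/\T_1)_+,\Sp)\to F(B\T_+,\Sp)$ be the inflation.
We need the following known form of the Segal conjecture for the circle.

\begin{proposition}\label{prop:splitting}
The map
\[ ({\rm Nm},{\rm inf}):\Sigma P\vee F(B(\T/\T_1)_+,\Sp)
   \longrightarrow F(B\T_+,\Sp)\]
is an equivalence.
\end{proposition}

\begin{proof}
The cofiber of ${\rm Nm}$ is the $p$-completion of the Tate spectrum
$\Sp^{t\T}$. Since $\Sp$ is bounded below, this is
$(\Sp^{t\T_1})^{h(\T/\T_1)}$ by \cite[Lemma~II.4.2]{NS}.
The composite of ${\rm inf}$ with the map to the cofiber is obtained by
taking $\T/\T_1$-homotopy fixed points of the unit
$\Sp\to\Sp^{t\T_1}$. The unit is an equivalence by the theorem of Lin and
Gunawardena, which is the Segal conjecture for the group of order $p$.
\end{proof}

\begin{definition}\rm
We let $b:F(B\T_+,\Sp)\to\Sigma\Sp$ be the projection onto $\Sigma P$
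followed by the map induced by $B\T\to\ast$.
We also write $b$ for the operation
$\Sp^{-1}(Z\times B\T)\to\Sp^0(Z)$ which it represents, and we put
\[ \beta_j=b\circ t_j:\Sp^0(Z\times B\T_j)\longrightarrow\Sp^0(Z).\]
\end{definition}

For any map $g:Z\to B\T$, the definition gives
\begin{equation}\label{eq:b}
 b\circ t_0={\rm id},\qquad b\circ{\rm inf}=0,\qquad
 b((g\times1)^*\nu)=1.
\end{equation}

Let $B\T_\infty$ be the mapping telescope of the spaces $B\T_j$.
The map $B\T_\infty\to B\T$ is a mod $p$ homology equivalence.
It therefore induces a continuous bijection of compact groups,
and hence a topological isomorphism
\begin{equation}\label{eq:telescope}
 \Sp^{-1}(Z\times B\T)\cong\lim_Y\,\Sp^{-1}(Z\times Y)
\end{equation}
for a finite complex $Z$. Here $Y$ runs over the finite subcomplexes
of $B\T_\infty$.

\begin{lemma}\label{lemma:continuity}
For a finite complex $Z$, the homomorphism
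$b:\Sp^{-1}(Z\times B\T)\to\Sp^0(Z)$ is continuous.
\end{lemma}

\begin{proof}
The inflation is induced by a map of spaces, so its image is compact.
The quotient by this image is an abelian pro-$p$ group. By
Proposition~\ref{prop:splitting}, it is isomorphic as a group to the
finitely generated $\Z_p$-module $P^0(Z)$. It thus has the $p$-adic
topology, and $b$ factors through it.
\end{proof}

\subsection{The delooping operator}

In the rest of this section $X$ is a $0$-connected spectrum whose
homotopy groups are finite $p$-groups.

We regard $X$ and $\Sp$ as $\Omega$-spectra with $k$th spaces $X_k$ and
$\Sp_k$, and we model suspension by shifting the index.
Each $X_k$ has the homotopy type of a countable CW-complex.
The pointed homotopy classes of maps $X_k\to\Sp_k$ form a compact group
\[ \mathcal M_k=\widetilde{\Sp}^k(X_k),\]
and looping gives continuous homomorphisms
$\Omega:\mathcal M_{k+1}\to\mathcal M_k$.
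The $\lim^1$-term in the Milnor sequence vanishes by compactness, so that
\begin{equation}\label{eq:milnor}
 [X,\Sp]=\lim_k\mathcal M_k .
\end{equation}

\begin{definition}\rm
For a pointed map $f:X_k\to\Sp_k$, we let $Df$ be the composite
\[ X_{k+1}\stackrel{t_0}{\longrightarrow}{\rm Map}(B\T,X_k)
   \stackrel{f_*}{\longrightarrow}{\rm Map}(B\T,\Sp_k)
   \stackrel{b}{\longrightarrow}\Sp_{k+1}.\]
This defines $D:\mathcal M_k\to\mathcal M_{k+1}$.
We put $\rho=\Omega D:\mathcal M_0\to\mathcal M_0$.
\end{definition}

Since $t_0$ and $b$ are maps of spectra, we have $\Omega D=D\Omega$ on
$\mathcal M_k$ for $k\ge1$. By induction, it follows that
\begin{equation}\label{eq:iterate}
 \rho^k=\Omega^kD^k\quad\mbox{on }\mathcal M_0.
\end{equation}

\begin{proposition}\label{prop:delooping}
The homomorphism $\Omega^\infty:[X,\Sp]\to\mathcal M_0$ is injective.
Its image meets every nonempty closed subset
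$\mathcal L\subset\mathcal M_0$ such that
$\rho(\mathcal L)\subset\mathcal L$.
\end{proposition}

\begin{proof}
Let $\lambda:X\to\Sp$ have components $\lambda_k\in\mathcal M_k$.
The naturality of $t_0$ and the identity $b\circ t_0={\rm id}$ give
$D\lambda_k=\lambda_{k+1}$. Thus $\lambda_0$ determines every $\lambda_k$,
and hence determines $\lambda$ by (\ref{eq:milnor}).

Take $f\in\mathcal L$, and let $\mathcal L_k\subset\mathcal M_k$ be the
inverse image of $\mathcal L$ under $\Omega^k$. This set is compact, and
it contains $D^kf$ by (\ref{eq:iterate}). An inverse limit of nonempty
compact Hausdorff spaces is nonempty, and an element of
$\lim_k\mathcal L_k$ gives the required map by (\ref{eq:milnor}).
\end{proof}

\subsection{Approximation by finite cyclic groups}

We now compute $\rho$ from the values of $f$ in degree $0$.

An element $f\in\mathcal M_0$ induces by composition natural maps
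$X^0(Z)\to\Sp^0(Z)$ and $X^{-1}(Z)\to\Sp^{-1}(Z)$, where we identify
$X^{-1}(Z)$ with the set of pointed homotopy classes $\Sigma Z_+\to X_0$.
We denote both maps by $f$. With this notation,
\begin{equation}\label{eq:rho}
 (\rho f)(x)=b\,f(t_0x)\qquad\mbox{for }x\in X^0(Z).
\end{equation}

\begin{proposition}\label{prop:approximation}
Let $Z$ be a countable CW-complex. For $f\in\mathcal M_0$ and
$x\in X^0(Z)$, we have
\[ (\rho f)(x)=\lim_{j\to\infty}\beta_j\,f(\tr_jx)
   \quad\mbox{in }\Sp^0(Z).\]
\end{proposition}

\begin{proof}
By naturality we may assume that $Z$ is finite. Put $z_j=\tr_jx$.
In view of (\ref{eq:telescope}), (\ref{eq:rho}) and
Lemma~\ref{lemma:continuity}, it is enough to prove the following:
for each finite subcomplex $Y$ of $B\T_\infty$, the classes $t_jf(z_j)$
and $f(t_0x)$ agree on $Z\times Y$ for all large $j$.

Up to homotopy, the map $Y\to B\T$ factors through some $B\T_i$.
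For $j\ge i$, the resulting lift $Y\to B\T_j$ trivializes the pullback
to $Y$ of the principal bundle $B\T_j\to B\T$. We obtain a bundle map
\[ h:S^1\times Z\times Y\longrightarrow Z\times B\T_j \]
over $Z\times Y\to Z\times B\T$.

By the double coset formula, the restriction of $z_j$ to $Z\times B\T_i$
is $p^{j-i}z_i$. Since $X^0(Z\times Y)$ is a finite $p$-group, the class
$h^*z_j$ vanishes on $\{1\}\times Z\times Y$ for all large $j$.
For such $j$ we can write $h^*z_j=q^*v$ with $v\in X^{-1}(Z\times Y)$.
Compatibility of the transfer with pullback and
(\ref{eq:trivial-bundle}) give
\[ v=(t_jz_j)|_{Z\times Y}=(t_0x)|_{Z\times Y}.\]

Now $h$ and $q$ are maps of spaces and $f$ is pointed, so that
$h^*f(z_j)=q^*f(v)$. Applying (\ref{eq:trivial-bundle}) in the theory
$\Sp$, we conclude that
\[ (t_jf(z_j))|_{Z\times Y}=f(v)=f(t_0x)|_{Z\times Y}.\qedhere\]
\end{proof}


\section{The logarithm}\label{section:logarithm}

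From now on $X=sl_1\Sp$, so that $X_0=SL_1\Sp$.
We evaluate elements of $\mathcal M_0$ on classifying spaces
of finite $p$-groups, and classify the maps $sl_1\Sp\to\Sp$.

\subsection{Burnside rings}

We first collect the facts on Burnside rings which we need.
A general reference is \cite{tomDieck}.

For a finite $p$-group $G$, let $A(G)$ be the Burnside ring, and put
$\widehat A(G)=A(G)\otimes\Z_p$. The marks $\phi_K$ embed $A(G)$ in a
product of copies of $\Z$, indexed by the conjugacy classes of subgroups,
and the index of the image is a power of $p$.
We have $\phi_K\equiv\phi_1\pmod p$ for all $K$.
By the Segal conjecture, proved by Carlsson~\cite{Carlsson},
the natural map
\[ \widehat A(G)\longrightarrow\Sp^0(BG) \]
is an isomorphism of rings. It is compatible with transfers and with
pullback along homomorphisms. It follows that
\[ U(G):=(sl_1\Sp)^0(BG)=\{x\in\widehat A(G)\mid\phi_1(x)=1\},\]
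which is a finitely generated $\Z_p$-module under multiplication.
The homomorphism $\Log=(\log\phi_K)_K$ has finite kernel and open image.
It therefore induces an isomorphism
\begin{equation}\label{eq:Log}
 \Log:U(G)\otimes\Q\stackrel{\cong}{\longrightarrow}
 \prod_{(K),\,K\neq1}\Q_p .
\end{equation}

For $H\le G$, the transfer $U(H)\to U(G)$ of the theory $sl_1\Sp$ is the
multiplicative induction $N_H^G$. This is the continuous extension of the
operation $Y\mapsto{\rm Map}_H(G,Y)$ on finite $H$-sets
(see \cite{Segal} and \cite[VIII.1]{May}). Its marks are
\begin{equation}\label{eq:norm}
 \phi_K(N_H^Gx)=\prod_{KgH\in K\backslash G/H}\phi_{g^{-1}Kg\cap H}(x).
\end{equation}
In particular, if $B$ is a finite abelian $p$-group and
$K\le H\times B$, then
\begin{equation}\label{eq:norm-central}
 \phi_K(N_H^{H\times B}x)=\phi_{K\cap H}(x)^{|B|/[K:K\cap H]}.
\end{equation}

The next lemma says that finite $p$-groups detect enough.

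\begin{lemma}\label{lemma:detection}
{\rm(1)} If $f\in\mathcal M_0$ vanishes on $U(G)$ for all finite
$p$-groups $G$, then $f=0$.

{\rm(2)} Every element of $\pi_*\Sigma^\infty SL_1\Sp$ comes from
$\pi_*\Sigma^\infty BG$ under some map $BG\to SL_1\Sp$,
where $G$ is a finite $p$-group.
\end{lemma}

\begin{proof}
By the Barratt-Priddy-Quillen theorem \cite{BP}, there is a $p$-local
homology equivalence $B\Sigma_\infty\to SL_1\Sp$. Hence
\[ \Sp^0(SL_1\Sp)=\lim_m\Sp^0(B\Sigma_m),\qquad
   \pi_*\Sigma^\infty SL_1\Sp=
   \mathop{\rm colim}_m\,(\pi_*\Sigma^\infty B\Sigma_m)_{(p)},\]
where the $\lim^1$-term vanishes by compactness.
Both statements follow by using the transfer to a Sylow $p$-subgroup
of $\Sigma_m$.
\end{proof}

We turn to the operations $\beta_j$. For a homomorphism $\chi:H\to\T$,
let $\Gamma_\chi\le H\times\T$ be its graph, and put
$\Gamma'_\chi=\Gamma_\chi\cdot\T_1$.

\begin{lemma}\label{lemma:beta}
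Let $H$ be a finite $p$-group, and let $j\ge1$.
For $y\in\widehat A(H\times\T_j)$, we have
\[ \phi_H(\beta_jy)=\frac1{p^j}\sum_{\chi:H\to\T_j}
   \left(\phi_{\Gamma_\chi}(y)-\phi_{\Gamma'_\chi}(y)\right).\]
\end{lemma}

\begin{proof}
By linearity we may assume that $y$ is the class of an orbit
$Y=(H\times\T_j)/K$. Let $Y^\circ$ be the complement of $Y^{\T_1}$,
which is the part of $Y$ on which $\T_j$ acts freely.
We claim that $\beta_j[Y]=[Y^\circ/\T_j]$.

Suppose that $K$ contains $\T_1$. Then $[Y]$ is inflated from
$H\times\T_j/\T_1$. The bundle $B\T_j\to B\T$ is the pullback of
$B(\T_j/\T_1)\to B(\T/\T_1)$, so $t_j[Y]$ is inflated as well.
Hence $\beta_j[Y]=0$ by (\ref{eq:b}), as claimed.

Otherwise $K$ is the graph of a homomorphism $\chi:H'\to\T_j$ for some
$H'\le H$, and $Y^\circ/\T_j=H/H'$. The operation $\beta_j$ is
represented by a map of spectra, so it commutes with the transfer from
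$H'$ to $H$. We may thus assume that $H'=H$.
In this case $t_j[Y]$ is the transfer of $1$ along the circle bundle
$B\Gamma_\chi\to BH\times B\T$, which is classified by
$m\circ(B\chi\times1)$. Therefore $t_j[Y]=(B\chi\times1)^*\nu$, and
$\beta_j[Y]=1$ by (\ref{eq:b}). This proves the claim.

A $\T_j$-orbit in $Y^\circ$ is stable under $H$ if and only if its $p^j$
points are fixed by $\Gamma_\chi$ for some $\chi:H\to\T_j$, and this
$\chi$ is unique. The number of $\Gamma_\chi$-fixed points in $Y^\circ$
is $\phi_{\Gamma_\chi}(Y)-\phi_{\Gamma'_\chi}(Y)$.
The formula follows.
\end{proof}

\subsection{The effect of a map of spectra}

The aim of this subsection is to show that a map $sl_1\Sp\to\Sp$ is
determined by a single $p$-adic integer.

For a nontrivial finite $p$-group $H$ and $x\in U(H)$, we put
\[ \partial_H(x)=\sum_{K\le H}\frac{\mu(K,H)}{[H:K]}\log\phi_K(x).\]
The homomorphism $\partial_H$ is nonzero by (\ref{eq:Log}).
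By a theorem of P.~Hall, $\mu(K,H)=0$ unless $K$ contains the Frattini
subgroup $\Phi(H)$. If $K$ contains $\Phi(H)$ and has index $p^i$, then
$\mu(K,H)=(-1)^ip^{\binom i2}$.

The factor in the next lemma is the deflation constant of Burnside ring
theory (see \cite[Chapter~5]{Bouc}). We obtain it by sorting subgroups
according to their intersection with a fixed subgroup, as
Torii~\cite[\S4]{Torii} does to compare Hecke operators of adjacent
heights.

\begin{lemma}\label{lemma:inflation}
Let $\pi:H\to\overline H$ be a surjection of nontrivial finite
$p$-groups, and put $d=d(H)$ and $e=d(\overline H)$.
For $x\in U(\overline H)$, we have
\[ \partial_H(\pi^*x)=\prod_{i=e}^{d-1}(1-p^{i-1})\cdot
   \partial_{\overline H}(x).\]
\end{lemma}

\begin{proof}
Let $V\to\overline V$ be the induced surjection of Frattini quotients.
Its kernel $N$ has dimension $d-e$. The subgroups which contribute to
$\partial_H$ correspond to the subspaces $W\subset V$, and
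$\phi_K(\pi^*x)=\phi_{\pi(K)}(x)$ depends only on the image
$\overline W$ of $W$ in $\overline V$.

Fix $\overline W$ of codimension $i$. A subspace $W$ of codimension $i+l$
with image $\overline W$ is given by the subspace $W\cap N$, which has
codimension $l$ in $N$, together with a lift of $\overline W$ to
$V/(W\cap N)$. The number of such $W$ is $\binom{d-e}{l}_p\,p^{l(e-i)}$,
where the first factor is a Gaussian binomial coefficient.
Hence the term corresponding to $\overline W$ occurs in
$\partial_H(\pi^*x)$ with coefficient
\begin{align*}
 &\sum_l(-1)^{i+l}p^{\binom{i+l}2-i-l+l(e-i)}\binom{d-e}{l}_p\\
 &\qquad=(-1)^ip^{\binom i2-i}
   \sum_l(-1)^lp^{\binom l2+l(e-1)}\binom{d-e}{l}_p .
\end{align*}
By the $q$-binomial theorem, the last sum is
$\prod_{s=0}^{d-e-1}(1-p^{e-1+s})$.
\end{proof}

We record one example. Let $G=(\Z/p)^2$, and put
\[ \delta=p\,[G/G]-\sum_{|K|=p}[G/K]+[G/1],\qquad
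   x_0=1-p^2+[G/1].\]
Then $\phi_G(\delta)=p$, and the other marks of $\delta$ vanish.
The element $x_0$ lies in $U(G)$, and $\phi_K(x_0)=1-p^2$ for $K\ne1$.
Hence
\begin{equation}\label{eq:example}
 \partial_G(x_0)=-\tfrac1p\log(1-p^2)\in p\,\Z_p^\times .
\end{equation}

\begin{proposition}\label{prop:constant}
For each $\lambda\in[sl_1\Sp,\Sp]$ there is a unique
$c(\lambda)\in\Z_p$ such that
\[ \phi_H(\lambda(x))=c(\lambda)\,\gamma_{d(H)}\,\partial_H(x) \]
for all nontrivial finite $p$-groups $H$ and all $x\in U(H)$.
The homomorphism $c:[sl_1\Sp,\Sp]\to\Z_p$ is injective.
\end{proposition}

\begin{proof}
The ring $A(H)$ acts on the value of any cohomology theory on $BH$, with
$[H/K]$ acting by restriction to $K$ followed by transfer.
The map $\lambda:U(H)\to\widehat A(H)$ is linear for this action.
By \cite{Gluck}, the element
\[ e_H=\sum_{K\le H}\frac{\mu(K,H)}{[H:K]}\,[H/K]\in A(H)\otimes\Q \]
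satisfies $\phi_H(e_H)=1$ and restricts to $0$ on all proper subgroups.
We therefore have $\phi_H\lambda(x)=\phi_H\lambda(e_H\cdot x)$
for $x\in U(H)\otimes\Q$.
The coordinates of $\Log(e_H\cdot x)$ vanish at proper subgroups,
and the coordinate at $H$ is $\partial_H(x)$ by (\ref{eq:norm}).
It follows from (\ref{eq:Log}) that $\phi_H\circ\lambda=c_H\partial_H$
for a unique $c_H\in\Q_p$.

Since $\lambda$ commutes with inflation,
Lemma~\ref{lemma:inflation} gives
\[ c_{\overline H}=c_H\prod_{i=d(\overline H)}^{d(H)-1}(1-p^{i-1}).\]
Taking $\overline H=H/\Phi(H)$, we see that $c_H$ depends only on
$d=d(H)$, and we denote it by $c_d$. Taking elementary abelian groups,
we get $c_d=(1-p^{d-1})c_{d+1}$ for $d\ge1$.
Thus $c_d=c(\lambda)\gamma_d$ for all $d\ge1$, where
$c(\lambda)=c_2/\gamma_2\in\Q_p$.

For $G=(\Z/p)^2$, the marks of $\lambda(x_0)$ vanish at all proper
subgroups, because $\gamma_1=0$ and $U(1)$ is trivial.
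By (\ref{eq:example}), we obtain
\begin{equation}\label{eq:delta}
 \lambda(x_0)\in c(\lambda)\,\Z_p^\times\,\delta .
\end{equation}
The coefficient of $[G/1]$ in $\delta$ is $1$, so $c(\lambda)\in\Z_p$.

If $c(\lambda)=0$, then $\lambda$ vanishes on $U(G)$ for all $G$.
Hence $\Omega^\infty\lambda=0$ by Lemma~\ref{lemma:detection}(1),
and $\lambda=0$ by Proposition~\ref{prop:delooping}.
\end{proof}

\subsection{Existence of the logarithm}

It remains to find a map $\lambda$ for which $c(\lambda)$ is a unit.
We shall apply Proposition~\ref{prop:delooping} to the following set.

\begin{definition}\rm
Let $\mathcal L$ be the set of all $f\in\mathcal M_0$ with the following
property. For each nontrivial finite $p$-group $H$, there are elements
$a(K,H)\in\Z_p$, indexed by the subgroups $K\le H$, such that
\[ \phi_H(f(x))=\sum_{K\le H}\frac{a(K,H)}{[H:K]}\log\phi_K(x)
   \qquad\mbox{for all }x\in U(H),\]
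and such that $a(H,H)\equiv1\pmod p$ if $H$ is not cyclic.
\end{definition}

For a fixed $H$, the pairs $(f,a)$ which satisfy these conditions form a
closed subset of a compact space. Hence $\mathcal L$ is closed in
$\mathcal M_0$. Let $f_0\in\mathcal M_0$ be the map $x\mapsto x-1$.

\begin{proposition}\label{prop:stable-set}
If $f=f_0$ or $f\in\mathcal L$, then $\rho f\in\mathcal L$.
\end{proposition}

\begin{proof}
If $f\in\mathcal L$, we choose coefficients $a(K,L)$ for $f$.
If $f=f_0$, we put $a(L,L)=1$, and $a(K,L)=0$ for $K\neq L$.
Let $H$ be a nontrivial finite $p$-group, and let $x\in U(H)$.

For a nontrivial finite $p$-subgroup $L$ of $H\times\T$,
formula (\ref{eq:norm-central}) g<br>ives
\begin{equation}\label{eq:w}
 \lim_{j\to\infty}\frac{\phi_L(f(\tr_jx))}{p^j}
 =\sum_{K\le L}\frac{a(K,L)}{[L:K\cap H]}\log\phi_{K\cap H}(x).
\end{equation}
Indeed, for $f\in\mathcal L$ the sequence is constant once
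$L\le H\times\T_j$. For $f=f_0$ we use
$\log u=\lim_m(u^{p^m}-1)/p^m$.
Denote the right hand side of (\ref{eq:w}) by $w(L)$.
By Proposition~\ref{prop:approximation} and Lemma~\ref{lemma:beta},
\[ \phi_H((\rho f)(x))=\sum_{\chi:H\to\T}
   \left(w(\Gamma_\chi)-w(\Gamma'_\chi)\right).\]

The group $\Gamma_\chi$ has order $|H|$. The group $\Gamma'_\chi$ has
order $p|H|$, and $\Gamma'_\chi=\Gamma'_{\psi}$ if and only if
$\chi^p=\psi^p$. So each group of the form $\Gamma'_\chi$ occurs for
exactly $|{\rm Hom}(H,\T_1)|=p^{d(H)}$ characters.
Consequently, $\phi_H((\rho f)(x))$ has the required form with
coefficients
\[ a'(M,H)=\sum_{\chi}\sum_{\substack{K\le\Gamma_\chi\\K\cap H=M}}
   a(K,\Gamma_\chi)
   -p^{d(H)-1}\sum_{L}\sum_{\substack{K\le L\\K\cap H=M}}a(K,L),\]
where $L$ runs over the distinct groups $\Gamma'_\chi$.
These coefficients lie in $\Z_p$ because $d(H)\ge1$.

When $M=H$, the first double sum has only the term with $\chi$ trivial
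and $K=H$. If $H$ is not cyclic, then $d(H)\ge2$, and so
$a'(H,H)\equiv a(H,H)\equiv1\pmod p$.
\end{proof}

\begin{theorem}\label{thm:logarithm}
The homomorphism $c:[sl_1\Sp,\Sp]\to\Z_p$ is an isomorphism.
In particular, there is a unique $\ell\in[sl_1\Sp,\Sp]$ such that
\[ \phi_H(\ell(x))=\gamma_{d(H)}\,\partial_H(x) \]
for all nontrivial finite $p$-groups $H$ and all $x\in U(H)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:stable-set}, the closed set $\mathcal L$ is
nonempty and stable under $\rho$. Proposition~\ref{prop:delooping}
provides a map of spectra $\lambda$ with
$\Omega^\infty\lambda\in\mathcal L$.
Take $G=(\Z/p)^2$ and $x=1+p\delta\in U(G)$.
The only nonzero coordinate of $\Log(x)$ is $\log(1+p^2)$, at $G$.
Computing $\phi_G(\lambda(x))$ in two ways, we find that
$c(\lambda)\gamma_2=a(G,G)$. Thus $c(\lambda)$ is a unit.
Since $c$ is $\Z_p$-linear and injective, it is an isomorphism.
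\end{proof}


\section{Comparison of the two infinite loop structures}
\label{section:comparison}

We now prove that $\ell$ is an equivalence on the cokernel of $J$,
and then determine its effect after $K(n)$-localization.

\subsection{The cokernel of $J$}

This subsection recalls the classical results which we use,
and translates them into statements about Burnside rings.

Let $F$ be the fiber of $\Sp\to\Sp_{K(1)}$, so that
$c_\oplus=\tau_{\ge1}F$. Subtracting $1$ gives an equivalence of spaces
$\Omega^\infty c_\otimes\simeq\Omega^\infty c_\oplus$ which covers $f_0$.
We identify these two spaces and call them $C$.
The spectrum $c_\oplus$ is $K(1)$-acyclic, since $F$ and all bounded above
spectra are $K(1)$-acyclic. As $L_{K(1)}$ factors through
$\Omega^\infty$ \cite{Bousfield2,Kuhn}, the spectrum $c_\otimes$ is
$K(1)$-acyclic too.

The spectrum $\Sp_{K(1)}$ is the fiber of $\psi^r-1$ on the $p$-complete
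real $K$-theory spectrum $KO_p$, where $r$ is a topological generator of
$\Z_p^\times/\{\pm1\}$. The map $\pi_i\Sp\to\pi_i\Sp_{K(1)}$ is injective
for $i\le1$ and surjective for $i\ge2$ (see \cite[\S4]{Bousfield1}).
In particular, $C$ is simply connected, and $\pi_*c_\oplus\to\pi_*\Sp$
is injective.

The following is Sullivan's splitting, a consequence of the Adams
conjecture (see \cite[V.4]{May} and \cite[Chapter~5]{MM}).

\begin{theorem}\label{thm:Sullivan}
There are a connected space $J$ and a pointed map $\alpha:J\to SL_1\Sp$
such that the product of $\alpha$ with the natural map $C\to SL_1\Sp$
is a homotopy equivalence $J\times C\to SL_1\Sp$.
The $J$-homomorphism $Spin\to SL_1\Sp$ factors through $\alpha$
up to homotopy.
\end{theorem}

In these references the second factor $C'$ has a different definition,
but it agrees with $C$. Indeed, $C'$ has trivial reduced $K$-theory by
Hodgkin-Snaith~\cite{HS}, so $C'\to SL_1\Sp$ lifts to $C$.
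The lift is injective on homotopy groups.
We have $\pi_1J\cong\pi_1\Sp$, and $\pi_iJ$ has the same order as
$\pi_i\Sp_{K(1)}$ for $i\ge2$. So $\pi_iC'$ and $\pi_iC$ have the same
order for all $i$, and the lift is an equivalence.

For a finite $p$-group $G$, we consider two ideals of $\widehat A(G)$:
\begin{align*}
 \mathfrak c(G)&=\ker\left(\Sp^0(BG)\to\Sp_{K(1)}^0(BG)\right),\\
 \mathfrak k(G)&=\{y\in\widehat A(G)\mid
   \phi_K(y)=0\mbox{ for all cyclic }K\le G\}.
\end{align*}

\begin{lemma}\label{lemma:ideal}
The image of $c_\oplus^0(BG)$ in $\widehat A(G)$ is $\mathfrak c(G)$, and
the image of $c_\otimes^0(BG)$ in $U(G)$ is $1+\mathfrak c(G)$. Moreover,
$4\,\mathfrak k(G)\subset\mathfrak c(G)\subset\mathfrak k(G)$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak c(G)$ is the image of
$F^0(BG)=c_\oplus^0(BG)\oplus\pi_0F$, and $\pi_0F\to\pi_0\Sp$ is zero.
This gives the first assertion, and the second follows by adding $1$.

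By Atiyah's theorem \cite{Atiyah}, $KU_p^{-1}(BG)=0$, and $KU_p^0(BG)$ is
the complex representation ring tensored with $\Z_p$. By character theory,
$\mathfrak k(G)$ is therefore the kernel of $\Sp^0(BG)\to KU_p^0(BG)$.
Complexification followed by realification is multiplication by $2$.
Hence $2$ annihilates both $KO_p^{-1}(BG)$ and the kernel of
$KO_p^0(BG)\to KU_p^0(BG)$. It follows that $4$ annihilates the kernel
of $\Sp_{K(1)}^0(BG)\to KU_p^0(BG)$, which proves the last assertion.
\end{proof}

\begin{lemma}\label{lemma:torsion}
The homomorphism $\Log$ is injective on $1+\mathfrak c(G)$.
\end{lemma}

\begin{proof}
This is clear for odd $p$. Let $p=2$, and let $u\in1+\mathfrak c(G)$
satisfy $\Log(u)=0$. Then all marks of $u$ are $\pm1$.
Since $A(G)$ has $2$-power index in $\prod\Z$, the element $u$ lies in
$A(G)$, where it is a unit.

By a theorem of Tornehave (see \cite{Yalcin}), for every unit $u$ of the
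Burnside ring of a $2$-group $G$ there is a real representation $V$ with
$\phi_K(u)=(-1)^{\dim V^K}$ for all $K\le G$.
In other words, $u$ is the equivariant degree of $-1:S^V\to S^V$.
The automorphism $-1$ of the vector bundle $EG\times_GV$ determines a map
$v:BG\to O$, and $u$ is the composite of $v$ with the $J$-homomorphism
$O\to GL_1\Sp$.

By Lemma~\ref{lemma:ideal}, $u$ factors through the simply connected
space $C$. The $J$-homomorphism is injective on $\pi_0$ and $\pi_1$,
so $v$ lifts to $Spin$. Thus $u$ also factors through $\alpha$.
Under the bijection
\[ [BG,SL_1\Sp]\cong[BG,J]\times[BG,C] \]
of Theorem~\ref{thm:Sullivan}, both components of $u$ are then trivial.
Hence $u=1$.
\end{proof}

\subsection{The equivalence}

We first restrict $\ell$ to the cokernel of $J$.

The composite $c_\otimes\to sl_1\Sp\stackrel{\ell}{\to}\Sp\to\Sp_{K(1)}$
is null, because $c_\otimes$ is $K(1)$-acyclic.
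Since $c_\otimes$ is also $0$-connected, we obtain a map of spectra
\[ \overline\ell:c_\otimes\longrightarrow c_\oplus \]
which covers $\ell$. By Lemma~\ref{lemma:ideal}, it follows that
$\ell(1+\mathfrak c(G))\subset\mathfrak c(G)$.

\begin{proposition}\label{prop:volume}
For every finite $p$-group $G$, the homomorphism
$\ell:1+\mathfrak c(G)\to\mathfrak c(G)$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $s$ be the number of conjugacy classes of noncyclic subgroups of $G$.
By Lemma~\ref{lemma:ideal}, the marks at these subgroups embed
$\mathfrak c=\mathfrak c(G)$ as a lattice in $\Q_p^s$.
Choose $N\ge2$ such that $\mathfrak c$ contains
$\mathfrak c_0=p^N\Z_p^s$.

The coordinates of an element of $1+\mathfrak c$ are units.
Hence its multiplicative coset modulo $1+\mathfrak c_0$ is equal to its
additive coset modulo $\mathfrak c_0$.
We also have $\Log(1+\mathfrak c_0)=\mathfrak c_0$.
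Using Lemma~\ref{lemma:torsion}, we get
\[ [\Log(1+\mathfrak c):\mathfrak c_0]
   =[1+\mathfrak c:1+\mathfrak c_0]=[\mathfrak c:\mathfrak c_0].\]
So the lattices $\Log(1+\mathfrak c)$ and $\mathfrak c$ have the same
Haar measure.

By Theorem~\ref{thm:logarithm}, on $1+\mathfrak c$ we have
$\ell=\Lambda\circ\Log$ for a linear endomorphism $\Lambda$ of $\Q_p^s$.
If the subgroups are ordered by size, then $\Lambda$ is triangular with
diagonal entries $\gamma_{d(H)}$. These are units since $d(H)\ge2$.
Thus $\Lambda$ is invertible and preserves Haar measure.
We conclude that $\ell$ is injective on $1+\mathfrak c$, and that its
image is a sublattice of $\mathfrak c$ with the same measure as
$\mathfrak c$. The image is therefore $\mathfrak c$.
\end{proof}

\begin{theorem}\label{thm:cokJ}
The map $\overline\ell:c_\otimes\to c_\oplus$ is an equivalence of spectra.
\end{theorem}

\begin{proof}
The two spectra have the same underlying space, so their homotopy groups
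are finite and have the same orders. It is enough to prove that
$\overline\ell$ is surjective on homotopy groups.

Let $y\in\pi_ic_\oplus$. By Theorem~\ref{thm:Sullivan}, there is a
retraction of spaces $SL_1\Sp\to C=\Omega^\infty c_\oplus$.
Its adjoint $\Sigma^\infty SL_1\Sp\to c_\oplus$ is surjective on homotopy
groups. By Lemma~\ref{lemma:detection}(2), there exist a finite $p$-group
$G$, a map $\kappa:\Sigma^\infty_+BG\to c_\oplus$, and an element
$z\in\pi_i\Sigma^\infty_+BG$ such that $y=\kappa_*z$.

The image of $\kappa$ in $\Sp^0(BG)$ lies in $\mathfrak c(G)$.
By Proposition~\ref{prop:volume}, it is equal to $\ell(u)$ for some
$u\in1+\mathfrak c(G)$. By Lemma~\ref{lemma:ideal}, we can lift $u$ to
a map $\widetilde u:\Sigma^\infty_+BG\to c_\otimes$.
The maps $\overline\ell\circ\widetilde u$ and $\kappa$ become homotopic
after composition with $c_\oplus\to\Sp$.
Since $\pi_ic_\oplus\to\pi_i\Sp$ is injective, we obtain
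$\overline\ell_*(\widetilde u_*z)=y$.
\end{proof}

\subsection{The $K(n)$-local logarithms}

Finally, we compare $\ell$ with the maps $\ell_n$,
and determine how $c_\otimes$ is attached to $j_\otimes$.

For $n\ge1$, the map $\ell_n:sl_1\Sp\to\Sp_{K(n)}$ is a
$K(n)$-localization. Hence the composite of $\ell$ with
$\Sp\to\Sp_{K(n)}$ is $\varepsilon_n\ell_n$ for a unique
$\varepsilon_n\in\pi_0\Sp_{K(n)}$.

We recall Rezk's formula. Let $D_n$ be the ring of full Drinfeld level
structures of all levels on the formal group of $E_n$.
It is a domain containing $\pi_0E_n$. For a finite $p$-group $G$,
a homomorphism $\sigma:\Z_p^n\to G$ determines a $\pi_0E_n$-algebra map
$\chi_\sigma:E_n^0(BG)\to D_n$, whose composite with
$\widehat A(G)\to E_n^0(BG)$ is the mark at the image of $\sigma$
\cite[Theorems~C and~D]{HKR}. For a quotient $\pi:\Z_p^n\to B$ of finite
order, let $\psi_B$ be the power operation
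$E_n^0(Z)\to E_n^0(Z\times BB)$ of the free transitive $B$-set,
followed by $\chi_\pi$ in the second variable.
Then \cite[Theorem~1.11]{Rezk} states that, for a unit $x\in E_n^0(Z)$,
\begin{equation}\label{eq:Rezk}
 \ell_n(x)=\frac1p\log\prod_{i=0}^n\ \prod_{B\cong(\Z/p)^i}
 \psi_B(x)^{(-1)^ip^{(i-1)(i-2)/2}},
\end{equation}
where $B$ runs over quotients of $\Z_p^n$.

\begin{proposition}\label{prop:chromatic}
The image of $\varepsilon_n$ in $\pi_0E_n$ is $\gamma_n$.
\end{proposition}

\begin{proof}
Let $G=(\Z/p)^n$, let $\sigma:\Z_p^n\to G$ be the reduction map, and take
$x\in U(G)$ with $\partial_G(x)\neq0$.
The unit $\Sp\to E_n$ is a map of $E_\infty$-rings, so it commutes with
$\ell_n$ and with power operations. The image of
$(\sigma,\pi):\Z_p^n\to G\times B$ surjects onto $B$ and meets $G$ in
$\sigma(\ker\pi)$. By (\ref{eq:norm-central}), we have
\[ \chi_\sigma(\psi_B(x))=\chi_{(\sigma,\pi)}(N_G^{G\times B}x)
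   =\phi_{\sigma(\ker\pi)}(x).\]
Since $(i-1)(i-2)/2-1=\binom i2-i$, formula (\ref{eq:Rezk}) gives
$\chi_\sigma(\ell_n(x))=\partial_G(x)$.
On the other hand, $\chi_\sigma(\ell(x))=\gamma_n\partial_G(x)$ by
Theorem~\ref{thm:logarithm}. The proposition follows.
\end{proof}

Because $c_\otimes$ is $K(1)$-acyclic, $\ell_1$ factors uniquely through
a map $j_\otimes\to\Sp_{K(1)}$, which we again call $\ell_1$.
The fiber of $j\to\Sp_{K(1)}$ is $\tau_{\le0}F$, and $j_\otimes$ is
$0$-connected. Thus a map $j_\otimes\to\Sp_{K(1)}$ has at most one lift
to $j$ up to homotopy.

\begin{theorem}\label{thm:units}
There is a homotopy pullback square
\[ \begin{array}{ccc}
   sl_1\Sp&\stackrel{\ell}{\longrightarrow}&\Sp\\[1mm]
   \big\downarrow&&\big\downarrow\\[1mm]
   j_\otimes&\stackrel{e}{\longrightarrow}&j
   \end{array}\]
in which $e$ is the unique lift of $\varepsilon_1\ell_1$.
If $p=2$, then $\varepsilon_1$ is the element of order $2$ in
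$\pi_0\Sp_{K(1)}\cong\Z_2\oplus\Z/2$.
If $p$ is odd, then $\varepsilon_1=0$ and
$sl_1\Sp\simeq\tau_{\ge1}j\vee c_\oplus$.
\end{theorem}

\begin{proof}
Let $e$ be the map of cofibers induced by $\overline\ell$ and $\ell$.
The square is a homotopy pullback by Theorem~\ref{thm:cokJ}, and $e$ lifts
$\varepsilon_1\ell_1$ by the definition of $\varepsilon_1$.
Since $\gamma_1=0$, Proposition~\ref{prop:chromatic} shows that
$\varepsilon_1$ lies in the kernel of $\pi_0\Sp_{K(1)}\to\pi_0KU_p$.
This kernel is trivial for odd $p$, and has order $2$ for $p=2$.

If $p$ is odd, then $e$ is null, and so
$sl_1\Sp\simeq j_\otimes\vee c_\oplus$. In this case
$j_\otimes\simeq\tau_{\ge1}j$ by the theorem of Tornehave and May
\cite[VIII.4]{May}.

Let $p=2$, and suppose that $\varepsilon_1=0$.
Then $\ell(U(G))\subset\mathfrak c(G)$ for every $G$.
For $G=(\Z/2)^2$, this gives $\delta\in\mathfrak c(G)$ by
(\ref{eq:delta}). But $1-\delta$ is different from $1$ and all its marks
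are $\pm1$, which contradicts Lemma~\ref{lemma:torsion}.
Hence $\varepsilon_1\neq0$.
\end{proof}


\end{document}
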